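\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\pf}{\noindent\textbf{Proof.} }

\begin{document}
\title{Critically fixed rational maps and the nef cone of the square of a curve, near the fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $C$ be a smooth complex projective curve of genus $g$, let $f_1,f_2$ be the classes of the fibres of $C\times C$, let $\Delta$ be the diagonal and put $\Theta:=\Delta-f_1-f_2$. Apart from the ray of $f_1$, the boundary rays of the positive cone in the span of these classes are generated by
$$D_\tau:=g\tau^2f_1+f_2+\tau\Theta,\qquad \tau\in\mathbb{R}.$$
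Vojta and Rabindranath proved that $D_\tau+(g-1)f_1$ is nef for any $C$. We show that, for a very general curve of any genus $g\geq3$, the class $D_\tau$ itself is nef whenever $|\tau|\geq 8$. If $g\geq4$ it is nef for all $\tau\geq4$. This determines the nef and pseudoeffective cones of $C\times C$ in explicit neighbourhoods of the two fibre classes, where both are round. In particular, the degrees of the two projections of a negative curve differ by a factor less than $64g$.

The proof degenerates $C$ to a union of four-pointed lines, the thickness of the nodes depending on $\tau$. An inequality on the square of the dual graph reduces the problem to curves in $\PP\times\PP$ with singularities at four points of the diagonal. These are controlled by moving the four points to the critical points of a rational map which fixes all of them.
\end{abstract}

\section{Introduction}

Let $C$ be a very general complex curve of genus $g\geq2$. The N\'eron--Severi group of $C\times C$ is generated by $f_1:=\{pt\}\times C$, $f_2:=C\times\{pt\}$ and $\Theta:=\Delta-f_1-f_2$, with
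$$f_1.f_2=1,\qquad \Theta^2=-2g,\qquad f_i^2=f_i.\Theta=0 .$$
The determination of its nef cone is a long-standing problem (cf. \cite{L} \S1.5 and \cite{FM}). The classes $D_\tau=g\tau^2f_1+f_2+\tau\Theta$ have square zero, and their rays tend to that of $f_1$ as $\tau\to\pm\infty$. Since $D_\tau.\Delta=g\tau^2-2g\tau+1$, the diagonal prevents $D_\tau$ from being nef when $|\tau-1|<\sqrt{1-1/g}$. All the other $D_\tau$ are nef precisely when $\Delta$ is the only irreducible curve of negative self-intersection. The closest earlier results are the following.

\begin{enumerate}
\item For any curve and any $\tau$, the class $D_\tau+(g-1)f_1$ is nef. For $\tau>0$ this comes from Vojta's proof of the Mordell conjecture over function fields \cite{V}, which uses classes close to a fibre. Rabindranath extended it to both signs, and deduced that the nef cone is not polyhedral (\cite{R}, Prop.~3.2).

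\item The symmetric class, $\tau=-1/\sqrt g$, is nef if $g$ is a perfect square, by Kouvidakis \cite{K}. For $g\geq10$, Ciliberto and Kouvidakis \cite{CK} reduced its nefness to Nagata's conjecture, which has recently been proved (\cite{O}, see also \cite{T}).

\item Fulger and Murayama \cite{FM} proved that $D_{-1}$ is nef for $g\geq3$, and improved the Vojta--Rabindranath bound for general curves. They ask whether the classes $D_\tau$ with $\tau<0$ are all nef in large genus.
\end{enumerate}

These results leave two questions open in the range considered by Vojta. Is the term $(g-1)f_1$ needed for large $|\tau|$? Can the rays of negative curves accumulate at a fibre class? We answer both in the negative, on either side of the fibre and in every genus $g\geq3$. More precisely (\S\ref{main}),
\begin{center}
\emph{$D_\tau$ is nef if $g\geq3$ and $|\tau|\geq8$, or if $g\geq4$ and $\tau\geq4$.}
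\end{center}
For $\tau>0$ this is the sharp form of Vojta's bound. For $\tau<0$ it says that $af_1+\big(1+\frac{g}{a-1}\big)f_2-\Delta$ is nef for $1<a\leq\frac98$, with no assumption that the genus be large. We do not determine the whole nef cone: a bounded interval of values of $\tau$, independent of $g$, is left.

The article is organized as follows.

Section \S2 attaches a height to curves in $\PP\times\PP$, in terms of four weighted points, and gives a criterion for it to be non-negative.

Section \S3 proves the local inequality. It bounds averages of two monomial valuations, and is stronger than the average of the bounds valid for each one. The gain comes from a curve which exists only for special positions of the four points, namely the graph of a critically fixed map \cite{CGNPP}. We compare the usual limit of a curve with its limit in the normal direction to that graph. This is a form of degeneration to the normal cone, as in \cite{CM}, and is related to the construction of nef classes from negative curves which do not deform (cf. \cite{DR}, \cite{PS}).

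Section \S4 attaches to a divisor on $C\times C$ a function on the square of the dual graph of a degeneration of $C$. Such squares were used for intersection theory by Zhang \cite{Z}.

In \S5 we choose the graph, sum the local inequalities and describe the cones near the fibres. The computation of the edge lengths is done in Appendix \textbf{A}.

\section{Heights of curves in $\PP\times\PP$}

A \emph{form of bidegree $(d,b)$} will be a non-zero polynomial $E(z,y)$ over a field of characteristic $0$, of degree at most $d$ in $z$ and homogeneous of degree $b$ in $y=(y_0,y_1)$.

\begin{defi}
Fix distinct scalars $p_1,\dots,p_4$ and, for each $i$, a basis $(\ell_i^+,\ell_i^-)$ of linear forms in $y$ and a real number $\xi_i$. Expand $E=\sum e_{jk}(z-p_i)^j(\ell_i^+)^k(\ell_i^-)^{b-k}$ and put
$$\mu_i(E):=\min\big\{j+\xi_i(k-\tfrac b2),\ e_{jk}\neq0\big\},\qquad h(E):=d-\sum_i\mu_i(E).$$
We call $h(E)$ the height of $E$. The $i$-th flag is the zero in $\PP$ of $\ell_i^+$ if $\xi_i\geq0$, and of $\ell_i^-$ otherwise. Its weight is $|\xi_i|$.
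\end{defi}

The height is additive on products. It depends on the bases and on $\xi$ only through the flags and their weights. It cannot increase when $E$, the $p_i$ and the flags specialize together. The next lemma is a parabolic version of the fact that symmetric powers of a semistable rank-$2$ bundle are semistable (cf. \cite{H}).

\begin{lem}\label{crit}
Assume $|\xi_1|=|\xi_2|\leq1$ and $|\xi_3|=|\xi_4|\leq1$, as well as the following:
\begin{enumerate}
\item the flags lying at any one point of $\PP$ have total weight at most $|\xi_1|+|\xi_3|$;
\item either $|\xi_1|+|\xi_3|\leq1$, or two of the flags coincide.
\end{enumerate}
Then $h(E)\geq0$ for every form $E$.
\end{lem}

\pf We may assume that the field is algebraically closed, that $E$ is irreducible and that $d=\deg_zE$. The case $b=0$ is clear.

Let $b\geq2$. The discriminant of $E$ with respect to $y$ is a non-zero polynomial in $z$ of degree at most $(2b-2)d$. Write $E=\sum_kE_k(z)(\ell_i^+)^k(\ell_i^-)^{b-k}$. The discriminant is a combination of products of $2b-2$ coefficients $E_k$, whose indices have mean $\frac b2$. It therefore vanishes at $p_i$ to order at least $(2b-2)\mu_i(E)$, which gives $h(E)\geq0$.

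Let $b=1$, so that $E$ defines the graph of a map of degree $d$. We have $\mu_i(E)\leq\frac12|\xi_i|$, and $\mu_i(E)=-\frac12|\xi_i|$ unless the map sends $p_i$ to the $i$-th flag. This settles $d\geq2$, and the first hypothesis settles $d=0$. For $d=1$ the claim is clear if $|\xi_1|+|\xi_3|\leq1$. Otherwise two flags coincide and the map, being injective, misses one of them. As the weights are equal in pairs, $\sum_i\mu_i(E)\leq1$. $\blacksquare$

\section{Four points on the diagonal}

Let $p=(p_1,\dots,p_4)$ be distinct complex numbers and $m\geq2$ an integer. We denote by $\mathcal L_m$ the space of pairs of polynomials $(P_0,P_1)$ such that $(z-p_i)^m$ divides $P_1-p_iP_0$ for every $i$. Let $\mathcal U_m$ be the open set of those $p$ for which $\mathcal L_m$ has no non-zero element of degree $<2m$.

For $p\in\mathcal U_m$, a dimension count gives two independent elements of $\mathcal L_m$ of degree $2m$, and their leading coefficients must be independent. They are the columns of a matrix $W(z)$, unique up to a constant factor on the right. Its determinant is a non-zero constant times $\prod_i(z-p_i)^m$. Writing $(w_0,w_1)=W(z)y$, we obtain
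\begin{equation}\label{frame}
w_1-p_iw_0=(z-p_i)^m\big(\ell_i^+(y)+O(z-p_i)\big),\qquad w_0=\ell_i^-(y)+O(z-p_i),
\end{equation}
where $(\ell_i^+,\ell_i^-)$ is a basis of linear forms. Proportionality of linear forms will be denoted by $\sim$.

\begin{lem}\label{flags}
For any $p\in\mathcal U_m$:
\begin{enumerate}
\item no three of the forms $\ell_i^\pm$, with distinct indices $i$, are proportional;
\item the relations $\ell_3^+\sim\ell_4^+$ and $\ell_3^-\sim\ell_4^-$ do not both hold;
\item if $p$ is general, $\ell_i^+\not\sim\ell_j^+$ and $\ell_i^-\not\sim\ell_j^-$ for all $i\neq j$.
\end{enumerate}
\end{lem}

\pf Let $S_i$ be the matrix defined by $\ell_i^\pm\circ S_i=\pm\ell_i^\pm$. By (\ref{frame}),
$$W^{-1}W'=\frac m2\sum_i\frac{1+S_i}{z-p_i}.$$
The left side is $2m/z+O(z^{-2})$ at infinity, hence $\sum_iS_i=0$.

The $S_i$ have no common eigenvector $y$. Otherwise $(Wy)'$ would be proportional to $Wy$, so $Wy$ would be a constant vector times a scalar polynomial. The latter would be divisible by $(z-p_i)^m$ for at least three indices, whereas its degree is $2m$.

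\begin{enumerate}
\item The common kernel of three such forms would be stable under three of the $S_i$, hence under the fourth.

\item Otherwise $S_3=S_4$ and $S_1+S_2=-2S_3$. Since $S_i^2=1$, the matrix $S_1-S_2$ has square zero and anticommutes with $S_3$. Its kernel thus contains an eigenvector of $S_3$, which is common to all the $S_i$.

\item The set $\mathcal U_m$ is irreducible and invariant under permutations of the points. If one of these relations held identically, it would hold for all pairs of indices, contradicting 1. $\blacksquare$
\end{enumerate}

We will use the following existence theorem (\cite{CGNPP}, Theorem 1). \emph{Let $d\geq2$, $n\leq d$, and let $1\leq m_1,\dots,m_n\leq d-1$ be integers with sum $2d-2$. Then there is a rational map of degree $d$ with exactly $n$ critical points, all fixed, of local degrees $m_i+1$.}

Recall also that any double transposition of four points of $\PP$ is induced by a M\"obius involution.

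\begin{lem}\label{special}
Let $M\geq2$ and let $(m,\epsilon)$ be either $(M,+1)$ or $(M+1,-1)$. There exists $p\in\mathcal U_m$ at which $\ell_1^\epsilon\sim\ell_2^\epsilon$ and $\ell_3^\epsilon\sim\ell_4^\epsilon$.
\end{lem}

\pf The theorem just quoted gives a map $\varphi=\varphi_1/\varphi_0$ of degree $2M=2m+\epsilon-1$, with fixed points $p_1,\dots,p_4$ of local degrees $m,m,m+\epsilon,m+\epsilon$. We may take these points finite.

Let $(P_0,P_1)\in\mathcal L_m$ have degree $<2m$. Then $P_1\varphi_0-P_0\varphi_1$ has degree at most $4m+\epsilon-2$ and at least $4m+\epsilon-1$ zeros. Hence $(P_0,P_1)=Q\cdot(\varphi_0,\varphi_1)$ for a polynomial $Q$, which vanishes at $p_3$ and $p_4$ if $\epsilon=-1$. Comparing degrees we get $Q=0$. Thus $p\in\mathcal U_m$.

If $\epsilon=+1$, the pair $(\varphi_0,\varphi_1)$ is an element of $\mathcal L_m$ of degree $2m$. If $\epsilon=-1$, so is its product with $(z-p_3)(z-p_4)$. In both cases this element is $Wy$ for a constant vector $y$, and $\ell_3^\epsilon(y)=\ell_4^\epsilon(y)=0$ by (\ref{frame}). The other relation follows on conjugating $\varphi$ by the involution inducing $(13)(24)$. $\blacksquare$

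\begin{defi}\label{adm}
Let $\tau=M+\eta$, with $M\geq2$ an integer and $0<\eta<1$. A pair $s<\tau<s'$ is called admissible in each of the following cases:
\begin{enumerate}
\item[(a)] $s=M$ and $s'=M+1$;
\item[(b)] $M-1\leq s\leq M-\eta$ and $s'\leq M+1$;
\item[(c)] $M\leq s$ and $M+2-\eta\leq s'\leq M+2$.
\end{enumerate}
We then write $\tau=(1-\theta)s+\theta s'$ and put $\delta:=\theta(1-\theta)(s'-s)$. The pair $s=s'=\tau$ is also called admissible, with $\theta=\delta=0$.
\end{defi}

For a form $F(z,w)$, let $\nu_i^s(F)$ be its order at the point $(p_i,p_i)$, when $z-p_i$ has weight $1$ and $w_1/w_0-p_i$ has weight $s$.

\begin{prop}\label{local}
Let $(s,s')$ be admissible and $p$ very general. Every form $F$, of bidegree $(a_F,b_F)$, satisfies
$$\nu_1^\tau(F)+\nu_2^\tau(F)+\sum_{i=3,4}\big((1-\theta)\nu_i^s(F)+\theta\,\nu_i^{s'}(F)\big)\ \leq\ a_F+(2\tau-\delta)\,b_F .$$
\end{prop}

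\pf Write $b=b_F$. For $m\in\{M,M+1\}$ the set $\mathcal U_m$ is not empty, by \S\ref{special}. Put $E(z,y):=F(z,W(z)y)$, a form of bidegree $(a_F+2mb,b)$. If $|\xi_i|\leq1$, the terms $O(z-p_i)$ in (\ref{frame}) have weight at least $1-\frac12|\xi_i|\geq\frac12|\xi_i|$. They may therefore be ignored in computing $\mu_i$, and $\mu_i(E)=\nu_i^{m+\xi_i}(F)-\frac12b\xi_i$. Hence
\begin{equation}\label{height}
h(E)=a_F+\frac b2\sum_i(m+\xi_i)-\sum_i\nu_i^{m+\xi_i}(F).
\end{equation}

If $s=s'=\tau$, we take for $m$ an integer nearest to $\tau$, and $\xi_i=\tau-m$ for all $i$. Then \S\ref{crit} applies, thanks to \S\ref{flags}.1, and proves the claim.

Otherwise we take $m=M$ in cases (a) and (b), and $m=M+1$ in case (c). In the latter case we also exchange the names of $\ell_i^+$ and $\ell_i^-$, and change the sign of each $\xi_i$. The two vectors $(\tau,\tau,s,s)$ and $(\tau,\tau,s',s')$ then correspond, in some order, to
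$$\xi'=(\zeta,\zeta,\zeta',\zeta')\quad\textrm{and}\quad\xi''=(\zeta,\zeta,\zeta'',\zeta''),$$
where $0<\zeta<\zeta'\leq1$, and either $\zeta''=0$ (case (a)) or $-1\leq\zeta''\leq-\zeta$. Let $h',h''$ be the two heights, and $\theta',\theta''\in\{\theta,1-\theta\}$ the corresponding coefficients. We have
$$\theta'(\zeta'-\zeta)=\theta''(\zeta-\zeta'')=\delta,$$
and by (\ref{height}) we must prove that $\theta'h'(E)+\theta''h''(E)\geq\delta b$.

The existence of a form of given bidegree, with given lower bounds on its orders, is a closed condition on $p$. There are countably many such conditions, and one which holds at a very general point holds everywhere. So it is enough to prove the inequality over $\CC((t))$, for a single point $p(t)$. We choose a general formal arc in $\mathcal U_m$ starting at the point given by \S\ref{special}, and take $W$ with coefficients in $\CC[[t]]$.

By \S\ref{flags}.1 we can use $y_0:=\ell_1^+$ and $y_1:=\ell_3^+$ as coordinates over $\CC[[t]]$. Up to units,
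$$\ell_2^+=y_0-\psi y_1\quad\textrm{and}\quad\ell_4^+=y_1-\chi y_0,$$
where $\chi,\psi\in t\CC[[t]]$ are non-zero by \S\ref{flags}.3. By the reduction of a form we mean its leading coefficient in $t$. Let $\overline E$ be the reduction of $E$, and $y_1^\rho$ the largest power of $y_1$ dividing it. Comparing the orders in $t$ of the coefficients of $y_1^ky_0^{b-k}$, we see that
\begin{itemize}
\item the reduction $E'$ of $E(z,y_0,\chi y_1)$ is divisible by $y_0^{b-\rho}$;
\item the reduction $E''$ of $E(z,\psi y_0,y_1)$ is divisible by $y_1^\rho$.
\end{itemize}
We now apply \S\ref{crit} to the remaining factors of these reductions.

\begin{enumerate}
\item After the substitution defining $E'$, the flags of $\xi'$ specialize to the zeros of $y_0,\ y_0,\ y_1,\ y_1-y_0$. They satisfy the hypotheses of \S\ref{crit} because $\zeta<\zeta'$, and the form $y_0$ has height $\zeta'-\zeta$. Hence
$$h'(E)\geq(b-\rho)(\zeta'-\zeta).$$

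\item Suppose $\zeta''\leq-\zeta$. The flags of $\xi''$ specialize to the zeros of $y_0,\ y_0,\ \ell_3^-,\ \ell_4^-$. These are three distinct points, by \S\ref{flags}.1 and \S\ref{flags}.2. As $\zeta\leq|\zeta''|$, \S\ref{crit} applies. The form $y_1$ has height $\zeta-\zeta''$, so the reduction $\overline E$ gives
$$h''(E)\geq\rho(\zeta-\zeta'').$$

\item Suppose $\zeta''=0$. After the substitution defining $E''$, the two flags of non-zero weight specialize to the zeros of $y_0$ and $y_0-y_1$. Again \S\ref{crit} applies, $y_1$ has height $\zeta$, and we obtain the same bound on $h''(E)$.
\end{enumerate}
Therefore $\theta'h'(E)+\theta''h''(E)\geq(b-\rho)\delta+\rho\delta=\delta b$. $\blacksquare$

\begin{remark}\label{twist}
The proposition also holds for the orders at the four points $(p_1,p_2)$, $(p_2,p_1)$, $(p_3,p_4)$, $(p_4,p_3)$. It suffices to apply to the second factor the involution inducing $(12)(34)$.
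\end{remark}

\section{Divisors on $C\times C$ and the square of the dual graph}

Let $\Gamma$ be a connected $4$-valent metric graph, with integer edge lengths and first Betti number $g$. Loops are allowed. We fix a vertex $O$. To each vertex $A$ we attach a projective line $P_A$, with distinct marked points indexed by the tangent directions at $A$. By the deformation theory of nodal curves, there is a stable curve $\mathcal C$ over $\CC[[t]]$ whose special fibre is obtained by gluing the $P_A$, and which has equation $zz'=t^l$ at the node of an edge of length $l$. Let $C$ denote its generic fibre.

We will freely make finite extensions of $\CC((t))$, keeping $\mathrm{val}(t)=1$. After such an extension and a blowing-up, any rational point $x\in\Gamma$ corresponds to a smooth rational component $P_x$. It has two marked points if $x$ is interior to an edge.

A point $(x,y)\in\Gamma\times\Gamma$ defines a valuation of the function field of $C\times C$ (cf. \cite{B}). If $z,w$ are the coordinates at the two nodes, and $x,y$ are measured along the corresponding edges, it is given by
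\begin{equation}\label{val}
\sum c_{jk}z^jw^k\ \longmapsto\ \min\{\mathrm{val}(c_{jk})+jx+ky\}.
\end{equation}
On a fixed non-zero rational function these valuations define a continuous function on $\Gamma\times\Gamma$, piecewise affine with rational coefficients.

We also need the potential kernel $J(x,y)$ of $\Gamma$ (cf. \cite{CR}). Hereafter $[\,\cdot\,]$ equals $1$ if the enclosed statement holds, and $0$ otherwise. The kernel is symmetric. As a function of $y$ it is piecewise affine, vanishes at $O$, and its outgoing slopes at $y$ have sum $[y=O]-[y=x]$. On a product of edges $e\times f$ it is the sum of $[e=f]\min(x,y)$ and a polynomial of degree at most $1$ in each variable.

Let $Z$ be an effective divisor on $C\times C$, numerically equivalent to $af_1+bf_2+c\,\Theta$. Then $Z-c\Delta$ acts trivially on the Jacobian, so there is a rational function $\Phi$ with
$$\mathrm{div}\,\Phi=Z-c\Delta-\mathfrak a\times C-C\times\mathfrak b,\qquad \deg\mathfrak a=a-c,\quad\deg\mathfrak b=b-c .$$
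The component group of the Jacobian is finite. After replacing $Z$ by a multiple, the line bundles of $\mathfrak a$ and $\mathfrak b$ therefore extend to $\mathcal C$ with degree zero on every component but $P_O$. We choose $\mathfrak a$ and $\mathfrak b$ to be divisors of rational sections of these extensions, invertible at the nodes.

\begin{defi}
Let $U(x,y)$ denote the valuation of $\Phi$ at $(x,y)$. We call $G:=U+cJ$ the potential of $Z$.
\end{defi}

\begin{lem}\label{pot}
Let $x,y\in\Gamma$ be rational points, and let $i$ and $f$ run over the tangent directions at $x$ and $y$ respectively. There exist a form $F$ on $P_x\times P_y$, of bidegree $(a_F,b_F)$, and real numbers $\alpha_i,\beta_f$, with the following properties.
\begin{enumerate}
\item $\sum_i\alpha_i=a[x=O]-a_F$ and $\sum_f\beta_f=b[y=O]-b_F$.

\item For $r,s\geq0$, the derivative of $G$ at $(x,y)$ along $(r\,i,s\,f)$ is
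$$\nu_{i,f}^{r,s}(F)+r\alpha_i+s\beta_f .$$
Here $\nu_{i,f}^{r,s}$ is the order, with weights $(r,s)$, at the pair of marked points $(i,f)$.

\item $b_F\leq b$.

\item Let $x$ be interior to an oriented edge, and let the real numbers $r_f$ have sum zero. Then the derivatives of $G$ at $(x,y)$ along the vectors $(r_f,f)$ have sum at most $b[y=O]$.
\end{enumerate}
\end{lem}

\pf 1) and 2). Let $\overline\Phi$ be the restriction of $t^{-U(x,y)}\Phi$ to $P_x\times P_y$. By (\ref{val}), the derivative of $U$ is $\nu_{i,f}^{r,s}(\overline\Phi)$. Off the lines through the marked points, the closure of $Z$ cuts out an effective divisor. Let $F$ be the equation of its closure in $P_x\times P_y$. The divisor of $\overline\Phi$ consists of:
\begin{itemize}
\item $\{F=0\}$, and the diagonal with multiplicity $-c[x=y]$;
\item lines avoiding the marked points, of total bidegree $-\big((a-c)[x=O],\,(b-c)[y=O]\big)$;
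\item the lines through the marked points, with multiplicities $\alpha_i'$ and $\beta_f'$, say.
\end{itemize}
The derivative of $U$ is thus
$$\nu_{i,f}^{r,s}(F)-c[x=y,\,i=f]\min(r,s)+r\alpha_i'+s\beta_f' .$$
Since the divisor has bidegree zero, $\sum\alpha_i'=c[x=y]+(a-c)[x=O]-a_F$. The derivative of $J$ is
$$[x=y,\,i=f]\min(r,s)+r\alpha_i''+s\beta_f'',$$
with $\sum\alpha_i''=[x=O]-[x=y]$. Analogous formulas hold for $\beta',\beta''$. We take $\alpha=\alpha'+c\alpha''$ and $\beta=\beta'+c\beta''$.

3) The $\beta_f$ are the outgoing slopes of the piecewise affine function $G(x,\cdot)$. Their sum over all $y$ vanishes. For fixed $x$, the non-negative numbers $b_F$ therefore have sum $b$.

4) Put the marked points of $P_x$ at $0$ and $\infty$, with $0$ in the positive direction, and write $F=\sum_jz^jF_j(w)$. As $\alpha_0+\alpha_\infty=-a_F$, the derivative along $(r_f,f)$ is
$$\beta_f+\min_j\big\{r_f(j+\alpha_0)+\mathrm{ord}_fF_j\big\},$$
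whatever the sign of $r_f$. We bound every minimum using one fixed $j$ with $F_j\neq0$. The sum is at most $\sum\beta_f+b_F=b[y=O]$. $\blacksquare$

\section{On the nef cone near the fibres}

We fix a sign $\epsilon=\pm1$ and a rational number $\tau=M+\eta>4$, where $M=\lfloor\tau\rfloor$ and $6\tau\notin\ZZ$. We put $u:=\tau-1$. Our aim is to prove that $Z.D_{\epsilon\tau}\geq0$ for a suitable graph $\Gamma$.

\begin{defi}\label{block}
A block is a metric graph with rational lengths, of one of three shapes:
\begin{enumerate}
\item a loop (genus $1$);
\item a banana, with two vertices joined by four edges (genus $3$);
\item a necklace, with three vertices, any two of them joined by two edges (genus $4$).
\end{enumerate}
Its edges are called strands. For a strand $\sigma$ of length $L$, let $T$ be the sum of $L$ and the resistance between the ends of $\sigma$ in the rest of the block. Put
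$$\lambda_\sigma:=L/T,\qquad u\lambda_\sigma=k_\sigma+\theta_\sigma\quad(k_\sigma\in\ZZ,\ 0\leq\theta_\sigma<1).$$
If $\theta_\sigma=0$ the strand is called plain, and has the single speed $\tau$. Otherwise it has two speeds,
$$1+\frac{k_\sigma}{\lambda_\sigma}\quad\textrm{and}\quad1+\frac{k_\sigma+1}{\lambda_\sigma},\qquad\textrm{with masses}\quad 1-\theta_\sigma\quad\textrm{and}\quad\theta_\sigma .$$
A banana or necklace is adapted if all its strands are plain, except for two parallel strands of equal length whose speeds form an admissible pair.
\end{defi}

The mean speed of any strand is $\tau$, and the speeds of a loop are the admissible pair $(M,M+1)$. We put $\delta_\sigma:=\theta_\sigma(1-\theta_\sigma)/\lambda_\sigma$, in agreement with \S\ref{adm}. In each block $\sum\lambda_\sigma$ equals the genus. This is Foster's identity, and it is explicit in the constructions of Appendix \textbf{A}.

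On a plain strand, identified with $[0,L]$, we call \emph{sites} the interior points
$$x=\frac{jT}{\tau-1}\quad(0<j<k_\sigma)\ \textrm{ if }\epsilon=+1,\qquad x=\frac{L+jT}{\tau+1}\quad(0\leq j\leq k_\sigma)\ \textrm{ if }\epsilon=-1.$$
There are at least $k_\sigma-1$ of them. We will be in one of two situations, in which \S\ref{lengths} provides the blocks.
\begin{enumerate}
\item[(I)] $\tau>8$ and $g\geq3$. There is an adapted banana with at least six sites.
\item[(II)] $\tau>4$, $\epsilon=+1$ and $g\geq4$. There is an adapted banana with at least two sites, or an adapted necklace with at least four.
\end{enumerate}
We form a chain of $\lfloor g/3\rfloor$ such bananas, or of $\lfloor g/4\rfloor$ such necklaces, by identifying a site of each block with a site of the next. No site is used twice. At least two, respectively four, sites remain, and we attach loops at as many of them as needed to reach genus $g$. After scaling, we have a $4$-valent graph $\Gamma$ with integer lengths. It has $g-1$ vertices, and $\sum_\sigma\lambda_\sigma=g$.

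At each vertex we number the directions so that $1,2$ belong to plain strands and $3,4$ carry the same admissible pair of speeds. At a glued vertex we require that $1,2$ belong to one strand and $3,4$ to the other. We give all the lines $P_A$ the same very general marked points, and apply \S4.

Let $A\mapsto A^*$ be the following permutation of the vertices. It is the identity if $\epsilon=+1$. If $\epsilon=-1$, it exchanges the two vertices of each banana and fixes the glued vertices. To a direction $i$ at $A$ we attach a direction $i^*$ at $A^*$. For $\epsilon=+1$ it is $i$. For $\epsilon=-1$ it is the direction along the same strand with the opposite orientation. Let $\partial_i^sG$ denote the derivative of $G$ at $(A,A^*)$ along $(i,s\,i^*)$.

\begin{prop}\label{strand}
Let $\sigma$ be a strand and $s=1+k/\lambda_\sigma$ one of its speeds. Let $i$ run over all the directions along $\sigma$, at all the vertices of $\Gamma$ lying on $\sigma$. Then
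$$\sum_i\partial_i^sG\ \geq\ 2\epsilon c\,s\lambda_\sigma-b\,sk .$$
\end{prop}

\pf Let $\Gamma_1$ be the union of $\sigma$ and of everything attached at its sites, and let $\Gamma_2$ be the rest of $\Gamma$, including the ends of $\sigma$. Copies of $\Gamma_1$ and $\Gamma_2$, joined alternately end to end, form an infinite cyclic cover $\widetilde\Gamma\to\Gamma$. When $\sigma$ is a loop, it is first cut open at its vertex.

Let $H$ be the harmonic function on $\widetilde\Gamma$ which equals $x+jT$ on the $j$-th copy of $\sigma=[0,L]$. It is constant on the parts attached at the sites. On the next copy of $\Gamma_2$ it is the potential of a unit current, with values in $[L+jT,(j+1)T]$. We will use the formula
\begin{equation}\label{mixed}
\partial_x\partial_yJ(x,y)=-H'(y)/T\qquad(x\in\sigma,\ y\neq x).
\end{equation}
To prove it, note that $\partial_xJ(x,\cdot)$ is harmonic except for a jump of $+1$ at $x$. The function $H/T$ descends to a function on $\Gamma$ which is harmonic except for a jump of $-1$ at $x$. Their sum is harmonic, hence constant.

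Put $X:=H/s$ if $\epsilon=+1$, and $X:=(L-H)/s$ if $\epsilon=-1$. Since $sL=L+kT$, the range $0\leq X\leq L$ runs through $k+1$ copies of $\sigma$ and the $k$ copies of $\Gamma_2$ between them. If $A$ is a vertex of $\Gamma$ with coordinate $x_A$ on $\sigma$, then $X=x_A$ at a copy of $A^*$ on one of these copies of $\sigma$. This is clear for the two ends, and the sites were defined so that it holds for them too.

Let $e=(x_0,x_1)\subset\sigma$ be an edge of $\Gamma$, of length $l$, and put $\Lambda_e:=X^{-1}(e)$. The closure of $\Lambda_e$ is a compact graph, obtained by adding two points of valence one. On it we consider
$$\gamma(y):=G(X(y),y).$$
Its outgoing slopes at the two added points are $\frac1s\partial_i^sG$, for the two directions $i$ pointing into $e$. At any point of $\Lambda_e$ its outgoing slopes have sum at most $0$, except that the bound is $b$ at points over $O$. Indeed $X$ is harmonic, so this follows from \S\ref{pot}.4 at the rational points, and $\gamma$ is smooth at the others.

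Off a finite set $U$ is affine along $\Lambda_e$, so (\ref{mixed}) gives $\gamma''=-2\epsilon c\,H'^2/(sT)$. Now $H$ carries a unit current and varies by $sl$ on $\Lambda_e$, so $\int_{\Lambda_e}H'^2=sl$. The sum of all the outgoing slopes of $\gamma$ equals $-\int\gamma''=2\epsilon c\,l/T$. If $n_e$ points of $\Lambda_e$ lie over $O$, the two derivatives $\partial_i^sG$ attached to $e$ therefore have sum at least
$$2\epsilon c\,s\,l/T-b\,s\,n_e .$$

It remains to see that $\sum_en_e=k$. If $O\in\Gamma_2$, there is one point over $O$ in each of the $k$ copies of $\Gamma_2$. Otherwise $O$ is a site of $\sigma$, or is attached at one, with coordinate $x_A$ say. There are then $k+1$ points over $O$ in the range. Exactly one of them lies in no $\Lambda_e$, namely the one at which $X=x_A$. $\blacksquare$

\begin{theo}\label{main}
Let $C$ be a very general complex curve of genus $g\geq3$. The class
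$$D_\tau=g\tau^2f_1+f_2+\tau\Theta$$
is nef on $C\times C$ for every real $\tau$ with $|\tau|\geq8$. If $g\geq4$, it is nef for every $\tau\geq4$.
\end{theo}

\pf We return to the notation fixed at the beginning of this section. The nef cone being closed, it suffices to treat $D_{\epsilon\tau}$ in situations (I) and (II).

For given integers $a,b,c$, the curves on whose square $af_1+bf_2+c\,\Theta$ is numerically equivalent to an effective divisor form a closed subset of the moduli space. A class which is effective for a very general curve is thus effective for all curves, and in particular for the geometric generic fibre of $\mathcal C$. So we must prove that any divisor $Z$ as in \S4 satisfies
$$Z.D_{\epsilon\tau}=a-2\epsilon g\tau c+g\tau^2b\ \geq\ 0 .$$

Let $\Sigma$ be the sum, over all the directions $i$ at all the vertices, of the mean of $\partial_i^sG$ over the speeds $s$ of the strand containing $i$. We bound $\Sigma$ in two ways.

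\begin{enumerate}
\item \emph{Along the strands.} On a strand $\sigma$, the integer $k$ of \S\ref{strand} has mean $u\lambda_\sigma$ and variance $\theta_\sigma(1-\theta_\sigma)$. The mean of $sk=k+k^2/\lambda_\sigma$ is therefore $\tau u\lambda_\sigma+\delta_\sigma$. Since $\sum\lambda_\sigma=g$, we obtain
$$\Sigma\ \geq\ 2\epsilon g\tau c-\Big(g\tau u+\sum_\sigma\delta_\sigma\Big)b .$$

\item \emph{At the vertices.} Let $F$ be the form given by \S\ref{pot} at $(A,A^*)$, and let $\delta_A$ be the number attached to the pair of speeds of the directions $3,4$ at $A$. With our numbering, $i\mapsto i^*$ is either the identity or $(12)(34)$. Hence \S\ref{local} or Remark \ref{twist} applies to $F$. By \S\ref{pot}.1 and \S\ref{pot}.2, the vertex $A$ contributes at most
$$a_F+(2\tau-\delta_A)b_F+\big(a[A=O]-a_F\big)+\tau\big(b[A^*=O]-b_F\big).$$
We have $\delta_A\leq\frac12<\tau$ and $b_F\leq b$, so this is at most
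$$a[A=O]+\tau b[A^*=O]+(\tau-\delta_A)b .$$
Each strand which is not plain has two ends, and each vertex with $\delta_A\neq0$ receives two such ends. Thus $\sum_A\delta_A=\sum_\sigma\delta_\sigma$. Summing over the $g-1$ vertices,
$$\Sigma\ \leq\ a+\Big(g\tau-\sum_\sigma\delta_\sigma\Big)b .$$
\end{enumerate}
When the two bounds are compared, the terms $\delta_\sigma$ cancel. We are left with
$$2\epsilon g\tau c\leq a+g\tau(1+u)b=a+g\tau^2b.\qquad\blacksquare$$

\begin{cor}
Let $C$ be a very general complex curve of genus $g\geq3$.
\begin{enumerate}
\item Let $D=\alpha f_1+\beta f_2+\gamma\,\Theta$ be a real class with $\alpha>0$ and $\alpha\geq64g\beta$. Then $D$ is nef if and only if it is pseudoeffective, if and only if $D^2\geq0$. The same holds with $\alpha$ and $\beta$ exchanged.

\item If an irreducible curve in $C\times C$ has negative self-intersection, the degrees $a,b$ of its two projections satisfy $a<64gb$ and $b<64ga$.
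\end{enumerate}
\end{cor}

\pf Each of the three conditions in 1) forces $\beta\geq0$. If $\beta=0$, each is equivalent to $\gamma=0$; for pseudoeffectivity, intersect with $D_\tau$ and let $\tau\to\pm\infty$. Let $\beta>0$ and put $\tau:=\gamma/\beta$. If $|\tau|\leq8$, then $D$ is a non-negative combination of $D_8$, $D_{-8}$ and $f_1$, and all three conditions hold. If $|\tau|\geq8$, their equivalence follows from the nefness of $D_\tau$ and the identities
$$D=\beta D_\tau+\frac{D^2}{2\beta}\,f_1,\qquad D.D_\tau=\frac{D^2}{2\beta}.$$
Statement 2) follows from 1). $\blacksquare$

\begin{remark}
The theorem says nothing about $-8<\tau<4$ (about $|\tau|<8$ if $g=3$), so it does not show that $\Delta$ is the only negative curve. The constants $4$ and $8$ come from our choice of blocks, and we do not claim that they are optimal. Some restriction is needed for $\tau>0$, since the diagonal excludes an interval which tends to $(0,2)$ as $g$ grows.
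\end{remark}

\appendix
\section{Construction of adapted blocks}

We keep the notation $\tau=M+\eta$ and $u=\tau-1$, with $\tau$ rational and $6\tau\notin\ZZ$.

\begin{lem}\label{real}
Rational numbers $\lambda_\sigma\in(0,1)$ come from a block in each of the following cases:
\begin{enumerate}
\item for a banana, if $\sum\lambda_\sigma=3$;
\item for a necklace, if the three numbers $d:=\lambda_\sigma+\lambda_{\sigma'}-1$, attached to the pairs of parallel strands, are positive with sum $1$.
\end{enumerate}
\end{lem}

\pf The resistance of the whole block between the ends of a strand is $L(T-L)/T$, that is, $L(1-\lambda_\sigma)$. For a banana we take $L=1/(1-\lambda_\sigma)$, and this resistance is $1$. For a necklace we take $L=d(1-d)/(1-\lambda_\sigma)$. Each pair alone then has resistance $d$, and the whole block has resistance $d(1-d)$ between the ends of that pair. $\blacksquare$

\begin{prop}\label{lengths}
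There exists:
\begin{enumerate}
\item if $\tau>8$, an adapted banana whose two plain strands have $k_\sigma\geq4$;
\item if $\tau>4$ and $\eta<\frac13$, an adapted banana whose plain strands have $k_\sigma=1,\ M-1$;
\item if $\tau>4$ and $\eta>\frac13$, an adapted necklace whose plain strands have $k_\sigma=1,\ M-1,\ 1,\ M-1$.
\end{enumerate}
\end{prop}

\pf We give the two strands which are not plain the value $\lambda=q/u$, for a number $q$ to be chosen. Let $\theta$ be the fractional part of $q$, and $r:=u/q$. The two speeds are $\tau-\theta r$ and $\tau+(1-\theta)r$. Condition \S\ref{adm}(b) reads
\begin{equation}\label{cond}
2\eta\leq\theta r\leq1+\eta,\qquad(1-\theta)r\leq1-\eta,
\end{equation}
and (c) is obtained from it on replacing $(\eta,\theta)$ by $(1-\eta,1-\theta)$. Each row of the following table gives an admissible pair.
$$\begin{array}{c|c|c|c}
\eta&\theta&r&\textrm{case}\\ \hline
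(0,1/3)&(1+3\eta)/2&(1,4/3]&\textrm{(b)}\\
(1/3,1/2)&(3\eta-1)/2&[4/3,5/3]&\textrm{(c)}\\
(1/2,2/3)&3\eta/2&[4/3,5/3]&\textrm{(b)}\\
(2/3,1)&(3\eta-2)/2&(1,4/3]&\textrm{(c)}
\end{array}$$
In the first and third rows, (\ref{cond}) is checked at the extreme values of $r$. The other two rows follow from these by the above symmetry.

\begin{enumerate}
\item The two ranges of $r$ correspond to $q\in[\frac34u,u)$ and $q\in[\frac35u,\frac34u]$. Both intervals have length $>1$, because $u>7$. We can thus choose $q$ in the required interval, with the fractional part given by the table. Then $K:=3u-2q$ is an integer, and $u<K\leq\frac95u$. Write $K=k_1+k_2$ with $|k_1-k_2|\leq1$, so that $4\leq k_i\leq\frac9{10}u+\frac12<u$. We apply \S\ref{real}.1 to $\frac1u(k_1,k_2,q,q)$.

\item Take $q=\frac12(3u-M)=u-\frac12(1-\eta)$. This falls in the first row of the table, and we apply \S\ref{real}.1 to $\frac1u(1,M-1,q,q)$.

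\item Take $q=M-2+2\eta$, so that $r=1+(1-\eta)/q\leq\frac54$. If $\eta<\frac12$, then $\theta=2\eta$ and (\ref{cond}) holds. If $\eta>\frac12$, put $\eta':=1-\eta$. Then $1-\theta=2\eta'$ and $r\leq1+\eta'$, whence
$$2\eta'\leq2\eta'r\leq1+\eta'\quad\textrm{and}\quad(1-2\eta')r\leq1-\eta',$$
which is case (c). The three pairs $\frac1u(1,M-1)$, $\frac1u(1,M-1)$ and $\frac1u(q,q)$ have
$$d=\frac{1-\eta}u,\qquad\frac{1-\eta}u,\qquad1-\frac{2(1-\eta)}u,$$
so \S\ref{real}.2 applies. $\blacksquare$
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{B} Berkovich V.G., \textit{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. \textbf{137} (1999).

\bibitem{CR} Chinburg T. \& Rumely R., \textit{The capacity pairing}, J. Reine Angew. Math. \textbf{434} (1993).

\bibitem{CK} Ciliberto C. \& Kouvidakis A., \textit{On the symmetric product of a curve with general moduli}, Geom. Dedicata \textbf{78} (1999).

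\bibitem{CM} Ciliberto C. \& Miranda R., \textit{Degenerations of planar linear systems}, J. Reine Angew. Math. \textbf{501} (1998).

\bibitem{CGNPP} Cordwell K., Gilbertson S., Nuechterlein N., Pilgrim K.M. \& Pinella S., \textit{On the classification of critically fixed rational maps}, Conform. Geom. Dyn. \textbf{19} (2015); numbering as in arXiv:1308.5895.

\bibitem{DR} Dionne C. \& Roth M., \textit{Seshadri constants on $\PP\times\PP$ and applications to the symplectic packing problem}, Forum Math. Sigma \textbf{13} (2025), e191.

\bibitem{FM} Fulger M. \& Murayama T., \textit{New constructions of nef classes on self-products of curves}, Math. Z. \textbf{302} (2022); arXiv:2101.09827.

\bibitem{H} Hartshorne R., \textit{Ample vector bundles on curves}, Nagoya Math. J. \textbf{43} (1971).

\bibitem{K} Kouvidakis A., \textit{Divisors on symmetric products of curves}, Trans. Amer. Math. Soc. \textbf{337} (1993).

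\bibitem{L} Lazarsfeld R., \textit{Positivity in Algebraic Geometry I}, Springer (2004).

\bibitem{O} OpenAI, \textit{Nagata's conjecture for plane curves}, preprint (2026), github.com/openai/math.

\bibitem{PS} Pokora P. \& Szemberg T., \textit{Lifting negative curves from finite fields and Seshadri constants at ten points}, arXiv:2610.06225.

\bibitem{R} Rabindranath A., \textit{Some surfaces with non-polyhedral nef cones}, Proc. Amer. Math. Soc. \textbf{147} (2019); arXiv:1502.06061.

\bibitem{T} Tevelev J., \textit{On OpenAI's proof of the Nagata conjecture}, arXiv:2610.30050.

\bibitem{V} Vojta P., \textit{Mordell's conjecture over function fields}, Invent. Math. \textbf{98} (1989).

\bibitem{Z} Zhang S.-W., \textit{Gross--Schoen cycles and dualising sheaves}, Invent. Math. \textbf{179} (2010).

\end{thebibliography}
\end{document}
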